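\documentclass[12pt, a4paper]{amsproc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propn}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\F}{\mathbb F}
\newcommand{\Hom}{\mathrm{Hom}}

\title[Elation generalised quadrangles]{Kantor families and elation generalised quadrangles of order $(q,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Payne conjectured, and Ott and Feng proved, that skew-translation generalised
quadrangles of order $(q,q)$, $q$ even, are translation generalised quadrangles.
We remove the skew-translation hypothesis. We show that (i) for even $q$, every
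elation generalised quadrangle of order $(q,q)$ is a translation generalised
quadrangle, (ii) for odd $q$, the elation group has class at most two and its
derived subgroup is the full group of symmetries about the base point, and
(iii) the normality axiom for AS-configurations is redundant when $q$ is an odd
prime power.
\end{abstract}

\maketitle

\section{Introduction}

A finite \emph{generalised quadrangle} of order $(s,t)$ is a point-line geometry
with $s+1$ points on each line and $t+1$ lines through each point, whose
incidence graph has diameter $4$ and girth $8$. We always take $s,t>1$. It is an
\emph{elation generalised quadrangle} (EGQ) with base point $P$ if some group
$G$ of automorphisms, the \emph{elation group}, fixes every line through $P$ and
acts regularly on the points not collinear with $P$. Two subclasses have received
most attention. If $G$ is abelian we have a \emph{translation} generalised
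quadrangle (TGQ). If $G$ contains $t$ \emph{symmetries about $P$}, that is,
automorphisms fixing every point collinear with $P$, we have a
\emph{skew-translation} generalised quadrangle (STGQ).

Our subject is the case $s=t=q$. Bamberg, Glasby and Swartz~\cite{BGS} deduced
from work of Ghinelli~\cite{Gh} and Yoshiara~\cite{Yo} that an STGQ of order
$(q,q)$, $q$ odd, is the symplectic quadrangle $\mathsf{W}(3,q)$. This was
obtained independently by K.~Thas~\cite{Th1}. For even $q$, Payne~\cite{Pa75}
conjectured that every STGQ of order $(q,q)$ is a TGQ. The case $q=8$ was settled
by computer in~\cite{BGS}. Ott~\cite{Ott} proved the conjecture when $q$ is not
a square (see also~\cite{Th2}), and Feng~\cite{Fe} completed the proof.

All of these arguments start from the normal subgroup of $q$ symmetries, whose
quotient carries a spread and is therefore elementary abelian. No such subgroup
is given in a general EGQ. Here Frohardt~\cite{Fr88} showed that $G$ is a
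$p$-group, the case of prime $q$ was settled in~\cite{BTV}, and there are results
under additional normality assumptions~\cite{CF,Ha}. Our main theorem needs no
such assumption.

\begin{theorem}\label{thm:even}
Let $q$ be even. Every elation group of a generalised quadrangle of order
$(q,q)$ is elementary abelian. In particular, every elation generalised
quadrangle of order $(q,q)$ is a translation generalised quadrangle.
\end{theorem}

The proof does not use the theorem of Ott and Feng, and so it also gives a new
proof of Payne's conjecture. For odd $q$ we obtain the following. Recall that a
\emph{triad} is a set of three pairwise noncollinear points, and that its
\emph{centres} are the points collinear with all three.

\begin{theorem}\label{thm:odd}
Let $\mathcal Q$ be an elation generalised quadrangle of order $(q,q)$, $q$ odd,
with base point $P$ and elation group $G$. Then
\begin{enumerate}[{\rm (i)}]
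\item $G$ has prime exponent and nilpotency class at most $2$;
\item $G'$ is the full group of symmetries about $P$;
\item every triad containing $P$ has $0$, $1$, $2$ or $q+1$ centres.
\end{enumerate}
In particular, $\mathcal Q$ is a translation generalised quadrangle unless there
is a nontrivial symmetry about~$P$.
\end{theorem}

One would like to prove that every EGQ of order $(q,q)$ is a TGQ or is
$\mathsf W(3,q)$. We fall short of this in one case: we have not excluded the
possibility that $q$ is odd and $1<|G'|<q$.

The STGQ of order $(q,q)$ correspond to \emph{AS-configurations}
(see~\cite{BGS}). These are families $U_0,\dots,U_{q+1}$ of subgroups of order
$q$ in a group $G$ of order $q^3$ such that
\begin{enumerate}
\item[(AS1)] $U_0\trianglelefteq G$, and
\item[(AS2)] $U_iU_j\cap U_k=1$ whenever $i,j,k$ are distinct.
\end{enumerate}
Our method also removes the first axiom from the classification for odd $q$.

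\begin{theorem}\label{thm:AS}
Let $q$ be an odd prime power, and let $U_0,\dots,U_{q+1}$ be subgroups of order
$q$ in a group $G$ of order $q^3$ which satisfy {\rm (AS2)}. Then one of them is
normal. Hence $G$ is a Heisenberg group and the family is the AS-configuration
of $\mathsf W(3,q)$.
\end{theorem}

Section~\ref{S:background} collects the facts we need about Kantor families. In
Section~\ref{S:structure} we show that the elation group has class at most $2$
and that its Frattini subgroup consists of symmetries. Theorems~\ref{thm:odd}
and~\ref{thm:AS} follow in Section~\ref{S:odd}, and Theorem~\ref{thm:even} is
proved in Section~\ref{S:even}.

\section{Background theory}\label{S:background}

Let $G$ be a group of order $q^3$. A \emph{Kantor family} in $G$ consists of
subgroups $A_i\le A_i^*$, for $0\le i\le q$, with $|A_i|=q$ and $|A_i^*|=q^2$,
such that
\begin{enumerate}
\item[(K1)] $A_iA_j\cap A_k=1$ for distinct $i,j,k$, and
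\item[(K2)] $A_i^*\cap A_j=1$ for distinct $i,j$.
\end{enumerate}
An EGQ of order $(q,q)$ is the coset geometry of a Kantor family in its elation
group~\cite[\S8.2]{PT}. The points not collinear with $P$ are the elements of
$G$, the remaining points other than $P$ are the cosets $A_i^*g$, and the lines
not through $P$ are the cosets $A_ig$. By \cite[Theorem~1]{Fr88}, the existence
of a Kantor family forces $q$ to be a prime power. Throughout, $q=p^n$ with $p$
prime.

Write $H^\#=H\setminus\{1\}$. By (K2) we have $G=A_i^*A_j$ for $i\ne j$. For
fixed $i$, the cosets $A_ib$ with $b\in A_j^\#$ and $j\ne i$ are distinct by
(K1), and they miss $A_i^*$ by (K2). Counting gives
\begin{equation}\label{E:partition}
G=A_i^*\ \sqcup\ \bigsqcup_{j\ne i}\ \bigsqcup_{b\in A_j^\#}A_ib .
\end{equation}
We put
\[
N=\bigcap_i A_i^*,\qquad \nu(g)=|\{i: g\in A_i^*\}|.
\]
If $g\notin\bigcup_iA_i$, then $\{P,1,g\}$ is a triad with $\nu(g)$ centres.

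\begin{lemma}\label{lem:three}
If $q+1$ subgroups $A_i$ of order $q$ satisfy {\rm (K1)}, then any three of them
generate $G$.
\end{lemma}

\begin{proof}
Suppose that a maximal subgroup $H$ contains $A_i$ and two other members. The
cosets $A_ib$ with $b\in(H\cap A_j)^\#$, $j\ne i$, are distinct, and there are
at least $2(q-1)+(q-2)(q/p-1)\ge q^2/p$ of them. But $A_i$ has only $q^2/p-1$
nontrivial cosets in $H$.
\end{proof}

For $H\le G$ let $e_H=|H|^{-1}\sum_{h\in H}h\in\mathbb CG$. Put $e_i=e_{A_i}$,
$e_i^*=e_{A_i^*}$, $f_i=e_i-e_i^*$ and $E=\sum_if_i$. The next lemma is a form
of the group ring identities and the integrality condition of
Feng~\cite[\S2]{Fe}.

\begin{lemma}\label{lem:E}
For a Kantor family, $f_iE=2f_i$ for all $i$. Hence $E/2$ is an idempotent, and
$\chi(E)$ is an even integer for every character $\chi$ of $G$.
\end{lemma}

\begin{proof}
By \eqref{E:partition}, $\sum_{j\ne i}e_ie_j=f_i+qe_G$. For $j\ne i$ we have
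$e_i^*e_j=e_ie_j^*=e_i^*e_j^*=e_G$, so $f_if_j=e_ie_j-e_G$. Thus
$\sum_{j\ne i}f_if_j=f_i=f_i^2$.
\end{proof}

\begin{lemma}\label{lem:involution}
If $q$ is even and $g^2=1$, then $\nu(g)$ is odd.
\end{lemma}

\begin{proof}
We have $\nu(1)=q+1$, and $\nu(g)=1$ for $g\in A_i^\#$. So let
$g\notin\bigcup_iA_i$. If $g\notin A_i^*$, then by \eqref{E:partition} there is
a unique $j\ne i$ with $g\in A_i^\#A_j^\#$. Then $g=g^{-1}\in A_j^\#A_i^\#$, and
$g\notin A_j^*$. This pairs off the $q+1-\nu(g)$ indices $i$ with
$g\notin A_i^*$.
\end{proof}

We use two standard facts about functions $\F_2^m\to\F_2$; see
\cite[Chapters 13 and 15]{MS}.
\begin{enumerate}
\item[(B1)] A nonzero function of degree at most $r\le m$ has support of size at
least $2^{m-r}$. If equality holds, the support is an affine subspace.
\item[(B2)] Let $Q$ be a quadratic form whose bilinear radical has index $d^2$.
The mean of $(-1)^Q$ is $0$ if $Q$ is nonzero on the radical. Otherwise it is
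$1/d$ or $-1/d$, according as the form induced modulo the radical has plus or
minus type.
\end{enumerate}

\section{The structure of groups admitting a Kantor family}\label{S:structure}

In this section $G$ has order $q^3$, and one of the following holds:
\begin{enumerate}
\item[(O)] $p$ is odd, and $A_0,\dots,A_q$ are subgroups of order $q$
satisfying (K1);
\item[(E)] $p=2$, $q\ge8$, and the $A_i\le A_i^*$ form a Kantor family.
\end{enumerate}
We count maximal subgroups, in the spirit of work on groups with many large
disjoint subgroups such as~\cite{Fr87}.

Let $\Phi=\Phi(G)$ and $V=\Hom(G,\F_p)$. For $H\le G$ let
$H^\circ=\{\lambda\in V:\lambda(H)=0\}$, a subspace of order $|G:H\Phi|$. Put
\[
V_i=A_i^\circ,\qquad \varphi_i=|A_i\cap\Phi|,\qquad \kappa=|V|/q=q^2/|\Phi|,
\]
so that $|V_i|=\kappa\varphi_i$. Call $i$ \emph{good} if $\varphi_i=1$, in which
case $A_i$ is elementary abelian, and \emph{bad} otherwise. Let $\gamma$ be the
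number of good indices.

By Lemma~\ref{lem:three}, a nonzero element of $V$ lies in at most two of the
$V_i$. So for every subset $X\subseteq V\setminus\{0\}$,
\begin{equation}\label{E:cover}
\sum_i|V_i\cap X|\le2|X|.
\end{equation}
For a Kantor family we also put $V_i^*=(A_i^*)^\circ$. This is a nonzero
subspace of $V_i$ which meets $V_j$ trivially for $j\ne i$. Hence in that case
\begin{equation}\label{E:cover2}
\sum_i\bigl(|V_i\cap X|+|V_i^*\cap X|\bigr)\le2|X|.
\end{equation}

\begin{lemma}\label{lem:good}
In case {\rm (O)}, $\gamma>q/3+3/2$. In case {\rm (E)},
$\sum_i\varphi_i\le 2q-1$. In both cases $\gamma\ge3$ and $\Phi=G'$.
\end{lemma}

\begin{proof}
Take $X=V\setminus\{0\}$. In case (O), \eqref{E:cover} reads
$\sum_i(\kappa\varphi_i-1)\le2(q\kappa-1)$. Since $\kappa\varphi_i=|V_i|\ge3$,
this gives $\sum_i\varphi_i<3q$. So some index is good, and $\kappa\ge3$. The
same inequality now gives $\gamma+3(q+1-\gamma)\le\sum_i\varphi_i<7q/3$, as
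required. In case (E), \eqref{E:cover2} gives
$\kappa\sum_i\varphi_i\le2(q\kappa-1)$, so
$\gamma+2(q+1-\gamma)\le\sum_i\varphi_i\le2q-1$.

In both cases $\gamma\ge 3$. By Lemma~\ref{lem:three}, $G$ is generated by
elements of order $p$, and so $\Phi=G'$.
\end{proof}

Let $G_3=[G',G]$. The group $W=G'/G_3$ is elementary abelian because $G/G'$ is.
Put $\Theta=\Hom(W,\F_p)$, and regard its elements as functions on $\Phi$. Each
nonzero $\theta\in\Theta$ defines a nonzero alternating form
$B_\theta(x,y)=\theta([x,y])$ on $G/\Phi$. Let $Z_\theta$ be the preimage in $G$
of its radical, and write
\[
R_\theta=Z_\theta^\circ,\qquad |R_\theta|=|G:Z_\theta|=d_\theta^2 .
\]
Thus $d_\theta$ is a power of $p$ and $d_\theta\ge p$. We omit the subscript
when $\theta$ is understood. We have
\begin{equation}\label{E:ViR}
|V_i\cap R|=d^2|A_i\cap Z|/q .
\end{equation}
Totally isotropic subspaces of $G/Z$ have order at most $d$, so for $H\le G$,
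\begin{equation}\label{E:isotropic}
\theta(H')=0\quad\Longrightarrow\quad|H^\circ\cap R|\ge d .
\end{equation}
Applying this to a good $A_i$ gives $d\le\kappa$ and $|A_i\cap Z|\ge q/d$. A bad
$A_i$ meets $\Phi\le Z$ nontrivially. Hence
\begin{equation}\label{E:meet}
d<q\quad\Longrightarrow\quad A_i\cap Z\ne1\ \text{ for all } i.
\end{equation}

\begin{lemma}\label{lem:class3}
Suppose that $G_3\ne1$.
\begin{enumerate}[{\rm (i)}]
\item Some nonzero $\theta\in\Theta$ has $d_\theta\le|W|$.
\item If $H\le G$ and $H'G_3=G'$, then $|H'|\ge p|W|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $M\trianglelefteq G$ of index $p$ in $G_3$, and let $C$ be the centraliser
in $G$ of $G'/M$. Commutation induces a bihomomorphism
$W\times G\to G_3/M\cong\F_p$, so $1<|G:C|\le|W|$. The Three Subgroups Lemma
gives $[C',G]\le M$. For $g\notin C$, the map $w\mapsto[w,g]M$ is therefore a
nonzero element of $\Theta$ vanishing on $C'$, and (i) follows from
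\eqref{E:isotropic}.

In (ii) we cannot have $H\le C$, since then $[G',G]=[H'G_3,G]\le M$. So
$[H',H]\not\le M$, and in particular $H'\cap G_3\ne1$.
\end{proof}

When $p=2$ we follow~\cite[\S5]{BGS} and use the quadratic form
$Q_\theta(x)=\theta(x^2)$ on $G/\Phi$, whose polar form is $B_\theta$. For
$\lambda\in V$ let $\widehat Q(\lambda)$ be the mean of $(-1)^{Q+\lambda}$, and
let
\[
X_\theta=\{\lambda\in V:\widehat Q(\lambda)>0\}.
\]
By (B2), $\widehat Q$ takes the values $\pm1/d$ on one coset of $R$ and vanishes
elsewhere. Moreover, $\sum_{\lambda\in H^\circ}\widehat Q(\lambda)$ is the mean
of $(-1)^Q$ over $H$. Thus
\begin{equation}\label{E:walsh}
Q(H)=0\quad\Longrightarrow\quad\sum_{\lambda\in H^\circ}\widehat Q(\lambda)=1 .
\end{equation}
Taking $H=1$ shows that $|X_\theta|=d(d+1)/2$.

\begin{lemma}\label{lem:singular}
In case {\rm (E)}, a nonzero $\theta\in\Theta$ vanishes on $A_i\cap\Phi$ for at
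most $d_\theta+2$ indices $i$. In particular, $\gamma\le d_\theta+2$.
\end{lemma}

\begin{proof}
Suppose there are $m$ such indices. For each of them $Q(A_i)=0$, so
$|V_i\cap X_\theta|\ge d$ by \eqref{E:walsh}. Apply \eqref{E:cover} to
$X_\theta\setminus\{0\}$. If $0\notin X_\theta$ we get $md\le d(d+1)$. If
$0\in X_\theta$ we get $m(d-1)\le d(d+1)-2=(d+2)(d-1)$.
\end{proof}

\begin{propn}\label{propn:rank}
Every nonzero $\theta\in\Theta$ has $d_\theta\ge q$.
\end{propn}

\begin{proof}
{\sc Case (O).} Suppose that $d<q$. By \eqref{E:ViR} and \eqref{E:meet},
$|V_i\cap R|\ge3d^2/q$ for all $i$. So \eqref{E:cover} gives
$(q+1)(3d^2/q-1)\le2(d^2-1)$. Hence $d^2<q$, and so $d^2\le q/3$. On the other
hand, \eqref{E:cover} and \eqref{E:isotropic} give $\gamma\le2(d+1)$.
Lemma~\ref{lem:good} now yields $d^2+3/2<2d+2$, which is false as $d\ge3$.

{\sc Case (E).} We proceed in four steps.

\emph{Step 1: if $|\Phi|\ge4$, then $|W|\ge4$.} Otherwise $|W|=2$ and $G_3\ne1$.
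By Lemma~\ref{lem:class3}(i), the unique nonzero $\theta$ has $d=2$. So
$V_i\cap R\neq 0$ for at most six indices. For each of the others we have
$G=A_iZ$, so $A_i'G_3=G'$, and $\varphi_i\ge4$ by Lemma~\ref{lem:class3}(ii).
Then $\sum_i\varphi_i\ge4(q-5)+6>2q$, contrary to Lemma~\ref{lem:good}.

\emph{Step 2: if $d_\theta=q/2$, then all but at most $q/2-1$ indices $j$
satisfy}
\begin{equation}\label{E:supplement}
G=A_j^*Z\quad\text{and}\quad|A_j^*\cap Z|=4 .
\end{equation}
Indeed, $|V_i\cap R|\ge d$ for all $i$, by \eqref{E:ViR} and \eqref{E:meet}. So
\eqref{E:cover2} gives
\[
\sum_j\bigl(|V_j^*\cap R|-1\bigr)\le2(d^2-1)-(2d+1)(d-1)=d-1.
\]
Since $|Z|=4q$, every $j$ with $V_j^*\cap R=0$ satisfies \eqref{E:supplement}.

\emph{Step 3: $|\Phi|\le q$.} Suppose not, so that $\kappa\le q/2$. By Step~1,
$\Theta$ has a subspace of order $4$. At least $5-2\varphi_i$ of its three
nonzero elements vanish on $A_i\cap\Phi$, and $\sum_i(5-2\varphi_i)\ge q+7$. By
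Lemma~\ref{lem:singular}, one of them, say $\theta$, has $d\ge(q+1)/3>q/4$. As
$d\le\kappa$, we get $d=\kappa=q/2$.

For good $i$, \eqref{E:isotropic} now gives $V_i\le R$. This means that
$Z\le A_i\Phi$, so $[Z,A_i]\le G_3$. The good $A_i$ generate $G$, and hence
$[Z,G]\le G_3$. Let $H=A_j^*$ satisfy \eqref{E:supplement}. Then $H'G_3=G'$ and
$|H'|\le4$. However, $|H'|=|\Phi|=2q$ if $G_3=1$, and otherwise
$|H'|\ge2|W|\ge8$ by Lemma~\ref{lem:class3}(ii). This is a contradiction.

\emph{Step 4: conclusion.} If $i$ is bad, then by (K1) the other bad indices
yield distinct nontrivial cosets of $A_i\cap\Phi$ in $\Phi$. So there are at most
$|\Phi|/2$ bad indices, and $\gamma\ge q/2+1$ by Step~3. By
Lemma~\ref{lem:singular}, every nonzero $\eta\in\Theta$ has
$d_\eta\ge q/2-1$, and hence $d_\eta\ge q/2$.

Suppose that $d_\theta=q/2$. Then at least $q/2-1\ge3$ indices are bad, so
$|\Phi|\ge8$ and $|W|\ge4$. By Step~2, some good $j$ satisfies
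\eqref{E:supplement}. By \eqref{E:meet}, $A_j^*\cap Z\not\le\Phi$, and so
$|A_j^*\cap\Phi|\le2$. Some nonzero $\eta\in\Theta$ therefore vanishes on
$A_j^*\cap\Phi$. Now \eqref{E:isotropic} gives the contradiction
\[
d_\eta\le|V_j^*|=q|A_j^*\cap\Phi|/|\Phi|\le q/4. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:structure}
In cases {\rm (O)} and {\rm (E)}, the group $\Phi=G'$ is central and elementary
abelian, of order at most $q$. If the $A_i$ belong to a Kantor family, then
$\Phi\le N$ and every $A_i$ is elementary abelian.
\end{theorem}

\begin{proof}
We may assume that $\Phi\ne1$. Then $\Theta\ne0$, so $\kappa\ge q$ by
Proposition~\ref{propn:rank}; that is, $|\Phi|\le q$. If $G_3\ne1$, then
Lemma~\ref{lem:class3}(i) gives some $d_\theta\le|W|<q$, a contradiction. Hence
$\Phi=W$. If $\Phi\not\le A_i^*$, then some nonzero $\theta$ vanishes on
$A_i^*\cap\Phi$, and $d_\theta\le|G:A_i^*\Phi|<q$ by \eqref{E:isotropic}. So
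$\Phi\le N$. Finally, $A_i\cap N=1$ by (K2).
\end{proof}

\section{Elation generalised quadrangles and AS-configurations of odd order}\label{S:odd}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By Theorem~\ref{thm:structure}, $G$ has class at most $2$ and is generated by
elements of order $p$. As $p$ is odd, (i) follows.

The image of $E/2$ in $\mathbb C[G/G']$ is an idempotent, so its coefficients
become algebraic integers on multiplication by $|G:G'|$. For
$g\notin\bigcup_iA_iG'$, the resulting coefficient of $gG'$ is $-q\nu(g)/2$.
Hence $\nu(g)$ is even for all such $g$. We know that $G'\le N$. If
$z\in N\setminus G'$ and $a\in A_0^\#$, then $az\notin\bigcup_iA_iG'$ and
$\nu(az)=1$, a contradiction. So $N=G'$.

This normal subgroup fixes every coset $A_i^*g$, and so consists of symmetries
about $P$. The group of all symmetries about $P$ is semiregular on the points not
collinear with $P$ (see \cite[\S8.1]{PT}). It maps the point $1$ to points
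collinear with every $A_i^*$, that is, into $N$. This proves (ii).

We have $\nu=q+1$ on $N$ and $\nu=1$ on each $A_iN\setminus N$. Summing over the
remaining elements of $G$, on which $\nu$ is even, gives
\[
\sum\nu(g)=(q+1)(q^2-q|N|),\qquad
\sum\nu(g)(\nu(g)-1)=(q+1)q(q-|N|).
\]
Thus $\sum\nu(g)(\nu(g)-2)=0$, so $\nu(g)\in\{0,2\}$ for these elements. This
proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AS}]
Theorem~\ref{thm:structure}, applied to $q+1$ of the subgroups, gives
$G'\le\Z(G)$. Suppose that some $z\in\Z(G)$ lies in no $U_i$. By (AS2) and
counting cosets, for each $i$ there is a unique $j\ne i$ with
$z\in U_i^\#U_j^\#$. If $z=ab$ then also $z=ba$, so this pairs off the $q+2$
indices. As $q$ is odd, this is impossible.

Hence $\Z(G)\subseteq\bigcup_iU_i$. By (AS2), a subgroup of this union lies in a
single $U_i$. That $U_i$ contains $G'$, so it is normal. After renumbering we
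have an AS-configuration, and for odd $q$ the only one is that of
$\mathsf W(3,q)$ in the Heisenberg group~\cite[Corollary~3.4]{BGS}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:AS} fails for $q=2$: the four non-normal subgroups of order $2$
in the dihedral group of order $8$ satisfy (AS2).
\end{remark}

\section{Elation generalised quadrangles of even order}\label{S:even}

In the lemmas of this section we assume (E) and suppose, for a contradiction,
that $\Phi\ne1$. By Theorem~\ref{thm:structure}, $\Phi\le N$,
$\Theta=\Hom(\Phi,\F_2)$, and every $Q_\theta$ vanishes on every $A_i$. Let
$I=\{g\in G:g^2=1\}$. For $H\le G$, orthogonality of characters gives
\begin{equation}\label{E:count}
|I\cap H|=\frac1{|\Phi|}\sum_{\theta\in\Theta}\sum_{h\in H}(-1)^{Q_\theta(h)}.
\end{equation}
Given $\theta\ne0$, put
\[
K_i=\{g\in G:B_\theta(g,A_i)=0\},\qquad\rho_i=|A_i\cap Z_\theta|.
\]
Then $|K_i|=q^2\rho_i$. The radical of $B$ on $K_i$ is $A_iZ$, which has index
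$(d\rho_i/q)^2$ in $K_i$. We call $\theta$ \emph{special} if $K_i=A_i^*$ for
every $i$.

\begin{lemma}\label{lem:nonspecial}
Suppose that $\theta\ne0$ is not special. Then $d=2q$, $Z\le N$, $Q(Z)=0$, and
$Q$ has plus type on $G/Z$. If $K_i\ne A_i^*$, then
$K_i\cap A_i^*=A_iZ\langle x_i\rangle$, where $Q(x_i)=1$.
\end{lemma}

\begin{proof}
If $g\in K_i\setminus A_i^*$, write $g=ab$ with $a\in A_i$ and $b\in A_j$. Then
$b\in K_i$, so $Q(g)=B(a,b)=0$. Thus $Q$ vanishes on $K_i\setminus A_i^*$.

Suppose that $K_i\ne A_i^*$. As $|K_i|\ge q^2$, the subgroup $K_i\cap A_i^*$ is
proper in $K_i$. If $Q(K_i)=0$, then $K_i=A_iZ$ and $d=q/\rho_i$. Otherwise, by
(B1), $Q$ is nonzero on at least a quarter of $K_i$. It vanishes at the identity,
so $K_i\cap A_i^*$ has index $2$ in $K_i$ and is the kernel of a linear form
$\lambda$. Then $Q=(1+\lambda)\mu=\mu(\mu+\lambda)$ on $K_i$, for some linear
form $\mu\notin\{0,\lambda\}$. So $K_i/A_iZ$ is a hyperbolic plane,
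$d=2q/\rho_i$, and $K_i\cap A_i^*$ is as stated. In either case $Q(Z)=0$, and
$G/Z$ has a totally singular subspace of order $d$, so it has plus type. By
Proposition~\ref{propn:rank}, $d\in\{q,2q\}$.

Suppose that $d=q$, and write $X=X_\theta$. Then $0\in X\subseteq R$. By
\eqref{E:ViR} and \eqref{E:walsh}, $|V_j\cap X|=q(\rho_j+1)/2$ for every $j$. If
$\rho_j=1$, then $V_j\cap R\subseteq X$, and as $|Z|=q$ we obtain
\[
|V_j^*\cap X|=|G:A_j^*Z|=|A_j^*\cap Z|\ge|\Phi|\ge2 .
\]
So, whatever the value of $\rho_j$, each index contributes at least $q$ to the
left side of \eqref{E:cover2} for $X\setminus\{0\}$. This gives the contradiction
$q(q+1)\le q(q+1)-2$.

Hence $d=2q$, and the possibility $Q(K_i)=0$ does not arise. Finally,
$Z\le A_i^*$ whether or not $K_i=A_i^*$.
\end{proof}

\begin{lemma}\label{lem:special}
No nonzero $\theta\in\Theta$ is special.
\end{lemma}

\begin{proof}
Suppose that $\theta$ is special. Then $Z_\theta=\bigcap_iK_i=N$. We first use
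the parity argument of~\cite[\S2.2]{Fe}. The group $G/\ker\theta$ has derived
subgroup of order $2$, so a nonlinear irreducible character $\chi$ of it has
degree $d$ and vanishes outside $N$. Thus $\chi(e_i)=d/q$ and $\chi(e_i^*)=0$.
By Lemma~\ref{lem:E}, $(q+1)d/q$ is even, so $d\ge2q$.

If $\eta\ne0$ is not special, then $Z_\eta\le N$ and
$|G:Z_\eta|=4q^2\le|G:N|$. Hence $Z_\eta=N$ and $d_\eta=d$ for \emph{every}
$\eta\ne0$. In particular, $N$ is central.

Let $g\in I\setminus N$ and $\lambda=B_\theta(g,\cdot)\ne0$. Then
$\lambda\in V_j$ if and only if $g\in A_j^*$. By Lemmas~\ref{lem:three}
and~\ref{lem:involution}, $\lambda$ lies in exactly one $V_i$.
Lemma~\ref{lem:E}, applied to the character $(-1)^\lambda$, shows that
$\lambda\in V_i^*$. So $g$ lies in the radical $A_iN$ of $K_i$. With
$N_0=I\cap N$, it follows that $I=\bigcup_iA_iN_0$, and hence $|I|=q^2|N_0|$. By
\eqref{E:count} and (B2),
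\[
q^2|N_0|=\frac{q^3}{|\Phi|}\Bigl(1+\frac\sigma d\Bigr),
\]
where $\sigma$ is a sum of signs $\pm1$, one for each nonzero element of the
subspace $\Theta_0=\{\eta\in\Theta:Q_\eta(N)=0\}$.

Now $1+\sigma/d$ is an integral power of $2$, and $|\sigma|<|\Phi|\le d/2$. So
$\sigma=0$. Thus $|\Theta_0|-1$ is even, which forces $\Theta_0=0$. Squaring
therefore maps $N$ onto $\Phi$, and $|N|=|N_0||\Phi|=q$. But then $d=q$, a
contradiction.
\end{proof}

So Lemma~\ref{lem:nonspecial} applies to every $\theta\ne0$. The next proof uses
the eigenbases attached to the real representation of an extraspecial group, as
in~\cite{CCKS}.

\begin{lemma}\label{lem:never}
For every $\theta\ne0$ and every $i$, we have $K_i\ne A_i^*$.
\end{lemma}

\begin{proof}
The orthogonal space $G/Z$ has plus type and dimension $2n+2$. Since $Z\le N$,
the images $L_j$ of the $A_j$ are totally singular $n$-spaces which pairwise meet
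trivially. Recall that the \emph{generators} (totally singular $(n+1)$-spaces)
fall into two families, and that two generators are in the same family exactly
when their intersection has even codimension in each. Each $L_j$ lies in one
generator from each family.

The group $Z/\ker\theta$ is elementary abelian and central in $G/\ker\theta$.
Factoring out a complement in it to $\Phi/\ker\theta$ gives a quotient
$2_+^{1+2(n+1)}$ of $G$. Let $U$ be its faithful real orthogonal module of
dimension $2q$. On $U$ we have $e_j^*=0$, and $e_j$ is the orthogonal projection
onto a plane.

The preimage of a generator $M$ in the extraspecial group is elementary abelian,
with one-dimensional common eigenspaces. Call the unit vectors in these
eigenspaces \emph{$M$-vectors}. If $v$ is an $M$-vector, then
$\langle v,gv\rangle=0$ unless $gZ\in M$. So if a subgroup $H$ of the
extraspecial group maps isomorphically onto a subspace $L$ of $G/Z$, then
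\begin{equation}\label{E:norm}
\|e_Hv\|^2=\langle v,e_Hv\rangle\in\{0,\ |L\cap M|/|L|\},
\quad\text{with value $1/|L|$ if $L\cap M=0$.}
\end{equation}
For each of the two generators $M$ containing $L_j$, the plane $e_jU$ has an
orthonormal basis of $M$-vectors. Two such vectors have inner product $0$ or
$\pm1$ if they belong to the same generator. If they belong to different
generators, the squared inner product is $0$ or $1/2$ by \eqref{E:norm}, and
hence is $1/2$ because $\dim e_jU=2$.

For any generator $M$, put $M[j]=L_j+(M\cap L_j^\perp)$. This is a generator
containing $L_j$, and $\dim(M\cap M[j])=\dim(M\cap L_j)+1$. If $v$ is an
$M$-vector, then $e_jv$ is a multiple of an $M[j]$-vector, since the preimage of
$M\cap L_j^\perp$ commutes with $e_j$.

Now suppose that $K_i=A_i^*$, so that $L_i^\perp\cap L_j=0$ for all $j\ne i$. Fix
$k\ne i$. Choose generators $M\ge L_i$ and $M'\ge L_k$ in different families, an
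$M$-vector $v\in e_iU$, and an $M'$-vector $v'\in e_kU$. By Lemma~\ref{lem:E},
$\sum_{j\ne i,k}e_ie_je_k=0$ on $U$. So the $q-1$ numbers
\[
c_j=q\sqrt2\,\langle e_jv,e_jv'\rangle\qquad(j\ne i,k)
\]
have sum zero. Here $M\cap L_j=0$ and $\dim(M'\cap L_j)\le1$. If
$M'\cap L_j=0$, then $M[j]$ and $M'[j]$ are in different families, and
$c_j=\pm1$ by \eqref{E:norm}. Otherwise $M[j]=M'[j]$, and $c_j\in\{0,\pm2\}$.
Hence $M'$ meets $L_j$ nontrivially for an odd number of $j\ne i,k$. Also
$M'\cap L_i=0$, because $B$ pairs $L_i$ and $L_k$ nondegenerately.

Thus the preimage of $M'\setminus L_k$ in $G$ contains an odd number of elements
of $\bigcup_{j\ne k}A_j^\#$. This preimage is a coset of the normal subgroup
$A_kZ\le A_k^*$. By \eqref{E:partition} it contains either $0$ or $|Z|=q/4$ such
elements. As $q\ge8$, this is a contradiction.
\end{proof}

Fix $\theta\ne0$. By Lemmas~\ref{lem:nonspecial} and~\ref{lem:never}, the space
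$A_i^*/Z$ has the totally isotropic hyperplane $A_iZ\langle x_i\rangle/Z$, and
an element $y\in A_i^*$ outside this hyperplane is not in $K_i$. Multiplying
$x_i$ by an element of $A_i$, we may assume that $B(x_i,y)=0$. Therefore
\begin{equation}\label{E:radical}
\text{the radical of $B$ on $A_i^*/Z$ has codimension $2$, and $Q$ is nonzero on it.}
\end{equation}

\begin{lemma}\label{lem:order2}
We have $|\Phi|=2$. Moreover, each $A_i^*$ has a subgroup $Y_i$ of index $2$
which contains $A_i^*\cap A_j^*$ for all $j\ne i$.
\end{lemma}

\begin{proof}
By \eqref{E:count}, (B2) and \eqref{E:radical},
\[
|I\cap A_i^*|=\frac{q^2}{|\Phi|},\qquad
|I|=\frac{q^3}{|\Phi|}\Bigl(1+\frac{|\Phi|-1}{2q}\Bigr).
\]
Lemma~\ref{lem:involution} gives $\sum_i|I\cap A_i^*|\ge|I|+q|I\cap N|$, that is,
\[
|I\cap N|\le\frac{q(3-|\Phi|)}{2|\Phi|}.
\]
So $|\Phi|=2$, and there is only one $\theta\ne0$. As $Z\subseteq I\cap N$ and
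$|Z|=q/4$, equality holds. Thus every involution outside $Z$ lies in exactly one
$A_i^*$. Consequently $Q$ is anisotropic on each of the $2$-spaces
$T_{ij}=(A_i^*\cap A_j^*)/Z$.

Fix $i$. Let $Q_0$ be the quadratic form on $A_i^*/Z$ which is $0$ on the
radical in \eqref{E:radical} and $1$ elsewhere. It has the same polar form as
$Q$, so $Q+Q_0$ is a linear form, and it is nonzero by \eqref{E:radical}. Each
$T_{ij}$ is nondegenerate, so it meets the radical trivially and lies in the
kernel of $Q+Q_0$. Take $Y_i$ to be the preimage of this kernel.
\end{proof}

\begin{lemma}\label{lem:nucleus}
The subgroup $A_i^*\cap A_j^*$ is the same for all $i\ne j$.
\end{lemma}

\begin{proof}
Now $\dim V=3n-1$, $\dim V_i=2n-1$ and $\dim V_i^*=n$. We have
$(A_i^*\cap A_j^*)^\circ=V_i^*\oplus V_j^*$. So it suffices to prove that the set
$\Omega=\bigcup_iV_i^*$, which has size $q^2$, is a subspace.

By Lemma~\ref{lem:E}, each $\lambda\in V$ lies in an even number of the sets
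$V_j\setminus V_j^*$. Since $q+1$ is odd, the indicator functions satisfy
$1_\Omega=\sum_j1_{V_j}$ over $\F_2$. Hence $1_\Omega$ has degree at most $n$.
Fix $i$. The restrictions of $1_\Omega$ to the cosets of $V_i$ all have the same
terms of degree $n$. The restriction to $V_i$ itself is $1_{V_i^*}$, of degree
$n-1$. So every restriction has degree at most $n-1$. Each coset contains exactly
$q$ points of $\Omega$, because $V=V_i\oplus V_j^*$ for $j\ne i$. By (B1),
\emph{$\Omega$ meets each coset of $V_i$ in an affine subspace.}

Put $S_j=Y_j^\circ$. Then $|S_j|=2q$, and $V_j^*<S_j\le V_i^*\oplus V_j^*$ for
$i\ne j$. So $S_j\cap V_i^*$ has a unique nonzero element $v_{ij}$. For fixed
$j$, these $q$ elements make up $S_j\setminus V_j^*$, and in particular
$S_j\subseteq\Omega$. Each coset of $V_i$ contains some $x\in V_j^*$, and so
contains the two points $x$ and $x+v_{ij}$ of $\Omega$. By the previous
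paragraph, $\Omega+v_{ij}=\Omega$.

Finally, $S_i+S_j=V_i^*\oplus V_j^*$, so
$S_i\cap S_j=\{0,v_{ij},v_{ji},v_{ij}+v_{ji}\}$. Thus any two of the sets
$S_j\setminus V_j^*$ share at most one element, and their union has size at least
$q(q+1)-\binom{q+1}2>q^2/2$. This union lies in the subspace
$\{v:\Omega+v=\Omega\}$, which is contained in $\Omega$. So that subspace equals
$\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Recall that $q$ is a power of $2$. For $q\in\{2,4\}$ the quadrangle is
$\mathsf W(3,q)$, by \cite[Chapter~6]{PT}. Its automorphisms fixing every line
through $P$ form a group of order $q^3(q-1)$ with a normal elementary abelian
Sylow $2$-subgroup, and this subgroup must be $G$.

Let $q\ge8$ and suppose that $\Phi\ne1$. By Lemma~\ref{lem:nucleus}, the
$2$-space $T=T_{ij}$ lies in every $A_i^*/Z$. For each $i$ it meets the
hyperplane $(K_i\cap A_i^*)/Z$ in a nonzero vector $x$, and $B(x,\cdot)$ is then
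a nonzero element of $V_i$. There are three choices for $x$, and by
Lemma~\ref{lem:three} each serves at most two indices. So $q+1\le6$, a
contradiction. Hence $\Phi=1$.
\end{proof}

Payne~\cite{Pa76} showed that there are exactly two TGQ of order $(8,8)$, so the
classification in~\cite{BGS} extends as follows.

\begin{corollary}
An elation generalised quadrangle of order $(8,8)$ is isomorphic to
$\mathsf W(3,8)$ or to $T_2(\mathcal O)$, for an oval $\mathcal O$ of
$\mathsf{PG}(2,8)$ which is not a conic.
\end{corollary}

It remains open whether an EGQ of order $(q,q)$, $q$ odd, can have a group of
symmetries about its base point of order strictly between $1$ and $q$. A negative
answer, together with Theorems~\ref{thm:even} and~\ref{thm:odd}, would show that
every EGQ of order $(q,q)$ is a TGQ or is $\mathsf W(3,q)$. The arguments of this
section rely on the squaring map, and we know of no substitute for it when $q$ is
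odd.

\end{document}
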